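# A Galois Correspondence for Strictly Outer Actions of Locally Compact Groups, with a Splitting Theorem for Quantum Groups

Claude

*Autonomous unpublished manuscript*

*Abstract.* Let a locally compact group $G$ act on a von Neumann algebra $N$. Then $N'\cap(N\rtimes G)\subset N$ if and only if, for every Hilbert space $\mathcal H$, all von Neumann algebras between $1\otimes N$ and $B(\mathcal H)\otimes(N\rtimes G)$ are invariant under the dual coaction. This contains the intermediate subfactor conjecture of Boutonnet and Brothier and the Galois correspondence for minimal integrable actions. For a strictly outer action of a locally compact quantum group on a factor $N$, and any action of its dual on a von Neumann algebra $D$, we show that the algebras between $N$ and the braided tensor product $D\boxtimes N$ correspond exactly to the invariant subalgebras of $D$. Neither separability nor a conditional expectation is required.

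## 1. Introduction.

The Galois theory of operator algebras seeks to recover the intermediate algebras of an inclusion from its symmetries. An action of a locally compact group $G$ on a factor $N$ gives two maps defined on the closed subgroups $H\subset G$,
$$H\mapsto N\rtimes H,\tag{1.1}$$
$$H\mapsto N^H,\tag{1.2}$$
and one asks whether they exhaust the intermediate subfactors of $N\subset N\rtimes G$ and of $N^G\subset N$.

The case of finite groups goes back to Nakamura and Takeda [NT]. H. Choda [Ch] treated (1.1) for outer actions of discrete groups, assuming a normal expectation onto the intermediate algebra. Izumi, Longo and Popa [ILP] removed this assumption and settled (1.2) for minimal actions of compact groups and compact Kac algebras. Tomatsu [To] extended their theorem to compact quantum groups.

Boutonnet and Brothier [BB] conjectured that (1.1) is onto whenever the action is *strictly outer*, i.e. $N'\cap(N\rtimes G)=\mathbf C$. For totally disconnected groups this was proved in [BB] when $N$ is semifinite, and by Isono [I] when $N$ is $\sigma$-finite; see [N] for the comparison of the outerness hypotheses. Houdayer and Marrakchi [HM, Theorem 5.26] proved it for abelian groups acting on II$_1$ factors with trivial bicentralizer, a condition they verify for flows.

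A second kind of description is the splitting theorem of Ge and Kadison [GK]: if $N$ is a factor, a von Neumann algebra between $1\otimes N$ and $D\otimes N$ has the form $E\otimes N$. For related results on discrete crossed products see [CS], [S].

In this paper we prove theorems which contain both descriptions. For a locally compact group acting on an arbitrary von Neumann algebra, the condition $N'\cap(N\rtimes G)\subset N$ is equivalent to the invariance, under the dual coaction, of all algebras between $1\otimes N$ and $B(\mathcal H)\otimes(N\rtimes G)$ (Theorem 3.4). We deduce the conjecture of [BB], a splitting theorem for $N\rtimes G\subset(D\otimes N)\rtimes G$, and the bijectivity of (1.2) for minimal integrable actions (Theorems 3.5–3.7). For compact $G$ the last statement is the main theorem of [ILP].

One earlier paper needs separate mention. Enock [E] states a bijection between the intermediate subfactors of an irreducible regular depth 2 inclusion and the coideals of the associated quantum group. This statement covers Theorems 3.5 and 3.7 and Corollaries 4.6 and 4.7 below, although instances of it are treated as open in the later works just quoted. We have not checked the argument of [E] and make no use of it. For those four statements we claim a proof, not priority. Theorems 3.4, 3.6 and 4.5 lie beyond the statement of [E], as the inclusions in them need be neither irreducible nor of depth 2.

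The method of [ILP] is to construct a conditional expectation onto the intermediate algebra $L$. Here even an operator valued weight onto $L$ may fail to exist [BB, Theorem B]. We instead amplify $L$ and conjugate it by the multiplicative unitary, as in Takesaki duality, which produces an algebra with many square integrable elements. Analytic continuation along the modular group then shows that this algebra is invariant under the maps whose $L^2$-implementations belong to $N\vee JNJ$. No averaging is used.

The last section treats locally compact quantum groups. Its main result, Theorem 4.5, is the splitting theorem for $N\subset D\boxtimes N$. It reduces to the theorem of [GK] for the trivial group, and it implies the quantum Galois correspondences of [ILP] and [To].

## 2. Preliminaries.

We make no countability assumptions. Tensor products of von Neumann algebras are spatial, subalgebras are unital, and subscripts such as $W_{13}$ indicate legs. We write $\omega_{\xi,\eta}(x)=\langle x\xi,\eta\rangle$ and $\omega_\xi=\omega_{\xi,\xi}$. We freely use the slice map theorem: $x\in B(\mathcal H)\otimes R$ lies in $P\otimes R$ if and only if all $(\mathrm{id}\otimes\omega)(x)$, $\omega\in R_*$, lie in $P$.

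### 2-1. Weights and admissible maps.

Our reference for modular theory is [T]. Let $\psi$ be a normal semifinite faithful (n.s.f.) weight on $M$. Denote by $\Lambda:\mathfrak n_\psi\to H$, $J$, $\nabla$ and $\sigma$ its GNS map, modular conjugation, modular operator and modular group. Let $N\subset M$ be a von Neumann subalgebra with $\sigma_t(N)=N$ for all $t$, and set
$$\mathcal Q=N\vee JNJ,\qquad s_t=\mathrm{Ad}\,\nabla^{it}|_{\mathcal Q}.$$
For a linear map $\Phi$ on $M$ put $\Phi^\sharp(x)=\Phi(x^*)^*$.

**Definition 2.1.** A normal completely bounded map $\Phi:M\to M$ is *admissible* if $\Phi$ and $\Phi^\sharp$ preserve $\mathfrak n_\psi$ and there are $X_\Phi,Y_\Phi\in\mathcal Q$ with
$$\Lambda(\Phi(x))=X_\Phi\Lambda(x),\qquad \Lambda(\Phi^\sharp(x))=JY_\Phi J\Lambda(x),\qquad x\in\mathfrak n_\psi .$$
A linear space $\mathcal S$ of admissible maps is *ample* if it is stable under $\Phi\mapsto\sigma_t\Phi\sigma_{-t}$ and $\{X_\Phi;\Phi\in\mathcal S\}$ is $\sigma$-weakly dense in $\mathcal Q$.

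The admissible maps form an algebra, on which $\Phi\mapsto X_\Phi$ is multiplicative. If $\Phi$ is admissible, so is $\sigma_t\Phi\sigma_{-t}$, with operators $s_t(X_\Phi)$ and $s_t(Y_\Phi)$.

If $a,b\in N$ are entire for $\sigma$, then $\Phi(x)=axb$ is admissible, with $X_\Phi=aJ\sigma_{i/2}(b)^*J$. Sums of such maps will be called *elementary*. Their operators form a $\sigma$-weakly dense $*$-subalgebra of $\mathcal Q$, so the elementary maps form an ample space.

**Lemma 2.2.** *Let $f,g\in\mathcal Q_*$. If $f(X_\Phi)=g(Y_\Phi)$ for all $\Phi$ in an ample space $\mathcal S$, then the same holds for every admissible $\Phi$.*

*Proof.* Let $\Phi$ be admissible, $X=X_\Phi$ and $Y=Y_\Phi$. For $x\in\mathfrak n_\psi\cap\mathfrak n_\psi^*$ we have $\Phi(x)\in\mathfrak n_\psi\cap\mathfrak n_\psi^*$ and
$$\nabla^{1/2}X\Lambda(x)=J\Lambda(\Phi^\sharp(x^*))=Y\nabla^{1/2}\Lambda(x).$$
These vectors $\Lambda(x)$ form a core for $\nabla^{1/2}$, so $Y\nabla^{1/2}\subset\nabla^{1/2}X$.

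Let $\eta,\eta'$ have compact spectral support for $\log\nabla$. The function $F(z)=\langle X\nabla^{-iz}\eta,\nabla^{-i\bar z}\eta'\rangle$ is entire and bounded on horizontal strips. For real $t$,
$$F(t)=\langle s_t(X)\eta,\eta'\rangle,\qquad F(t-i/2)=\langle s_t(Y)\eta,\eta'\rangle .$$
With $k_r(z)=\sqrt{r/\pi}\,e^{-rz^2}$, $r>0$, Cauchy's theorem gives
$$\int k_r(t)s_t(Y)\,dt=\int k_r(t+i/2)s_t(X)\,dt.\tag{2.1}$$

By (2.1) and the invariance of $\mathcal S$, the normal functionals
$$\int k_r(t)\,f\circ s_t\,dt\quad\text{and}\quad\int k_r(t+i/2)\,g\circ s_t\,dt$$
agree on $\{X_\Phi;\Phi\in\mathcal S\}$, hence on $\mathcal Q$. For an arbitrary admissible $\Phi$, a second use of (2.1) yields
$$\int k_r(t)\big(f(s_t(X_\Phi))-g(s_t(Y_\Phi))\big)\,dt=0 .$$
Now let $r\to\infty$. Q.E.D.

### 2-2. Crossed products and dual weights.

We treat groups and quantum groups together, with the conventions of [KV], [V]. Let $(A,\Delta)$ be a locally compact quantum group, represented on the GNS space $K$ of its left Haar weight. Let $\hat A$ be the dual and $W\in A\otimes\hat A$ the multiplicative unitary. We denote by $\Gamma$ the opposite of the dual comultiplication, so that
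$$\Delta(a)=W^*(1\otimes a)W,\qquad \Gamma(b)=W(b\otimes1)W^*,\qquad(\mathrm{id}\otimes\Gamma)(W)=W_{12}W_{13}.\tag{2.2}$$
The GNS map $\hat\Lambda:\mathfrak n_{\hat h}\to K$ of the dual left Haar weight $\hat h$ satisfies
$$\hat\Lambda((\mathrm{id}\otimes\omega)\Gamma(b))=(\mathrm{id}\otimes\omega)(W)\hat\Lambda(b),\qquad b\in\mathfrak n_{\hat h},\ \omega\in\hat A_*.\tag{2.3}$$
The modular conjugations $J_A,\hat J$ of the two Haar weights satisfy $(\hat J\otimes J_A)W(\hat J\otimes J_A)=W^*$. The map $b\mapsto J_Ab^*J_A$ is an anti-automorphism of $\hat A$ which reverses $\Gamma$.

An action on $N$ is a normal unital embedding $\alpha:N\to A\otimes N$ with $(\mathrm{id}\otimes\alpha)\alpha=(\Delta\otimes\mathrm{id})\alpha$. Represent $N$ on the GNS space $H_\varphi$ of an n.s.f. weight $\varphi$. The crossed product is
$$M=\alpha(N)\vee(\hat A\otimes1)\subset B(K)\otimes N,$$
acting on $H=K\otimes H_\varphi$. The action is *strictly outer* if $\alpha(N)'\cap M=\mathbf C$. We need the following results.

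**(a)** [V, 2.2, 2.6, 2.7] The dual action $\hat\alpha:M\to\hat A\otimes M$ of $(\hat A,\Gamma)$ is
$$\hat\alpha(z)=W_{12}(\mathrm{id}\otimes\alpha)(z)W_{12}^*.\tag{2.4}$$
It sends $b\otimes1$ to $\Gamma(b)\otimes1$, and its fixed point algebra is $\alpha(N)$. There is also a unitary $\tilde W$ on $K\otimes K$ with $\hat\alpha(z)=\tilde W_{12}(1\otimes z)\tilde W_{12}^*$. Formula (2.4) identifies $B(K)\otimes N$ with the crossed product of $M$ by $\hat\alpha$, and $A'\otimes1$ with the canonical copy of the dual of $(\hat A,\Gamma)$ in it.

**(b)** [V, 2.5 and Section 3] The dual weight $\psi$ of $\varphi$ has GNS space $H$, with
$$\Lambda((b\otimes1)\alpha(n))=\hat\Lambda(b)\otimes\Lambda_\varphi(n),\qquad b\in\mathfrak n_{\hat h},\ n\in\mathfrak n_\varphi.\tag{2.5}$$
These elements span a $\sigma$-strong\*–norm core for $\Lambda$, and $\sigma_t\circ\alpha=\alpha\circ\sigma^\varphi_t$. The unitary $U=J(\hat J\otimes J_\varphi)$ satisfies $\alpha(n)=U(1\otimes n)U^*$, whence $J\alpha(N)J=1\otimes N'$. There is a positive self-adjoint operator $\delta$ on $K$ such that
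$$\psi((\omega_\xi\otimes\mathrm{id})\hat\alpha(z^*z))=\|\delta^{1/2}\xi\|^2\psi(z^*z),\qquad z\in\mathfrak n_\psi,\ \xi\in\mathrm{Dom}\,\delta^{1/2}.\tag{2.6}$$

**(c)** (Landstad's theorem; [NTs, Chapter II], [VV, Proposition 1.22].) Suppose a locally compact quantum group acts on $R$, and $R$ contains a copy of its von Neumann algebra on which the action is the comultiplication. Then $R$ is generated by that copy and the fixed point algebra.

**(d)** [V, 5.3, 6.2] The action is *minimal* if $(N^\alpha)'\cap N=\mathbf C$ and the slices $(\mathrm{id}\otimes\omega)\alpha(n)$ generate $A$. It is *integrable* if integration against the right Haar weight is a semifinite operator valued weight onto $N^\alpha$. A minimal action is strictly outer. If it is also integrable, there is an isomorphism $\theta:M\to J_\varphi(N^\alpha)'J_\varphi$ with $\theta(\alpha(n))=n$ and $(\mathrm{id}\otimes\theta)(W_{12})=U^*$.

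For a locally compact group $G$ we have $A=L^\infty(G)$ and $\hat A=L(G)$. Then $W$ is the function $g\mapsto\lambda_g$, and $\Gamma(\lambda_g)=\lambda_g\otimes\lambda_g$. We write $M=N\rtimes G$ and $u_g=\lambda_g\otimes1$.

We apply 2-1 to $\alpha(N)\subset M$ and the dual weight, so that $\mathcal Q=\alpha(N)\vee(1\otimes N')$. Since $\Lambda$ is closed, a normal completely positive map $\Phi$ is admissible as soon as $\Lambda\Phi=X\Lambda$ holds on the elements in (2.5) for some $X\in\mathcal Q$.

The next two lemmas are known consequences of duality.

**Lemma 2.3.** *(i) If $\alpha$ is strictly outer, then $\mathcal Q=A\otimes B(H_\varphi)$.*

*(ii) If $A=L^\infty(G)$ and $\alpha(N)'\cap M\subset\alpha(N)$, then $A\otimes1\subset\mathcal Q$.*

*Proof.* We have $\mathcal Q'=\alpha(N)'\cap(B(K)\otimes N)\supset A'\otimes1$. By (a), the bidual action on $B(K)\otimes N$ has fixed point algebra $M$. It therefore preserves $\mathcal Q'$, and (c) gives
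$$\mathcal Q'=(\alpha(N)'\cap M)\vee(A'\otimes1).$$
In case (i) this is $A'\otimes1$. In case (ii) it commutes with $A\otimes1$. Q.E.D.

**Lemma 2.4.** *Let $\gamma:R\to R\otimes C$ be a right action of a locally compact quantum group $(C,\Delta_C)$, and $E\subset R$ a von Neumann subalgebra with $\gamma(E)\subset E\otimes C$. If $x\in R$ and $\gamma(x)\in E\otimes C$, then $x\in E$.*

*Proof.* By [V, Theorem 2.7] applied to $\gamma|_E$, the algebra $\gamma(E)$ consists of the $z\in E\otimes C$ with $(\gamma\otimes\mathrm{id})(z)=(\mathrm{id}\otimes\Delta_C)(z)$. The element $\gamma(x)$ satisfies this equation, and $\gamma$ is injective. Q.E.D.

## 3. Galois Correspondence.

In this section we prove an invariance principle and apply it to group actions. We begin in the general setting of 2-1.

**Definition 3.1.** Given a Hilbert space $\mathcal K$ with a dense subspace $\mathcal K_0$, consider the left ideal
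$$\mathfrak n=\{x\in B(\mathcal K)\otimes M;\ \psi((\omega_\xi\otimes\mathrm{id})(x^*x))<\infty\ \text{ for all }\xi\in\mathcal K_0\}.$$
A von Neumann subalgebra $\mathcal L\subset B(\mathcal K)\otimes M$ is *$\psi$-semifinite* if $\mathcal L\cap\mathfrak n$ is $\sigma$-weakly dense in $\mathcal L$.

Everything below rests on the next proposition. Note that $\mathcal L$ is not required to be invariant under a modular group.

**Proposition 3.2.** *Let $\mathcal L\subset\mathcal L_1\subset B(\mathcal K)\otimes M$ be von Neumann algebras, with $\mathcal L$ $\psi$-semifinite. If $(\mathrm{id}\otimes\Phi)(\mathcal L_1)\subset\mathcal L$ for all $\Phi$ in an ample space, then this holds for all admissible $\Phi$.*

*In particular, a $\psi$-semifinite algebra containing $1\otimes N$ is invariant under $\mathrm{id}\otimes\Phi$ for every admissible $\Phi$.*

*Proof.* The $\sigma$-weak closure of the left ideal $\mathcal L_1\cap\mathfrak n$ contains $1$, so this ideal is dense in $\mathcal L_1$. The products $x_1^*x_2$ of its elements lie in $\mathfrak n\cap\mathfrak n^*$ and span a dense subspace of $\mathcal L_1$. By normality it suffices to treat $x\in\mathcal L_1\cap\mathfrak n\cap\mathfrak n^*$.

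Let $\{e_i\}$ be an orthonormal basis of $\mathcal K$. For $\xi\in\mathcal K_0$ put $x_i=(\omega_{\xi,e_i}\otimes\mathrm{id})(x)$. Since $\sum x_i^*x_i=(\omega_\xi\otimes\mathrm{id})(x^*x)$, the vector
$$\Lambda_\xi(x)=\sum_ie_i\otimes\Lambda(x_i)\in\mathcal K\otimes H$$
is well defined. The same applies to $x^*$.

Take $v=\xi\otimes J\Lambda(a)$ and $v'=\xi'\otimes J\Lambda(a')$, with $\xi,\xi'\in\mathcal K_0$ and $a,a'\in\mathfrak n_\psi$. Such vectors are total. Let $\Phi$ be admissible and $z=(\mathrm{id}\otimes\Phi)(x)$, so that $z^*=(\mathrm{id}\otimes\Phi^\sharp)(x^*)$. From $cJ\Lambda(a)=JaJ\Lambda(c)$ for $c\in\mathfrak n_\psi$, we get
$$zv=(1\otimes JaJX_\Phi)\Lambda_\xi(x),\qquad z^*v'=(1\otimes Ja'Y_\Phi J)\Lambda_{\xi'}(x^*).$$

For $y\in\mathcal L'\subset B(\mathcal K\otimes H)$, define normal linear functionals on $\mathcal Q$ by
$$f(X)=\langle(1\otimes JaJX)\Lambda_\xi(x),y^*v'\rangle,\qquad g(Y)=\langle yv,(1\otimes Ja'YJ)\Lambda_{\xi'}(x^*)\rangle .$$
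They do not depend on $\Phi$, and
$$\langle(yz-zy)v,v'\rangle=f(X_\Phi)-g(Y_\Phi).$$
By hypothesis this vanishes on an ample space, so by Lemma 2.2 it vanishes for every admissible $\Phi$. Thus $z\in\mathcal L''=\mathcal L$.

For the last assertion take $\mathcal L_1=\mathcal L$ and use the elementary maps. Q.E.D.

From now on $M$ is a crossed product as in 2-2. The following construction makes Proposition 3.2 available for every intermediate algebra.

**Lemma 3.3.** *Let $1\otimes\alpha(N)\subset L\subset B(\mathcal H)\otimes M$ be a von Neumann algebra. Put $\mathcal K=K\otimes\mathcal H$, and let $\mathcal K_0$ be the algebraic tensor product of $\mathrm{Dom}\,\delta^{1/2}$ and $\mathcal H$. Then*
$$\tilde L=W_{13}(B(K)\otimes L)W_{13}^*\subset B(\mathcal K)\otimes M$$
*contains $1_{\mathcal K}\otimes\alpha(N)$ and is $\psi$-semifinite.*

*Proof.* The legs refer to $K\otimes\mathcal H\otimes K\otimes H_\varphi$. For $z\in M$ the element $(\mathrm{id}\otimes\alpha)(z)_{134}$ lies in $B(K)\otimes1\otimes\alpha(N)\subset B(K)\otimes L$. Hence $\hat\alpha(z)_{134}\in\tilde L$ by (2.4). Taking $z\in\alpha(N)$ proves the first assertion.

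If $z\in\mathfrak n_\psi$, then $\hat\alpha(z)_{134}\in\mathfrak n$ by (2.6). So the closure of the left ideal $\tilde L\cap\mathfrak n$ contains $1$. Q.E.D.

For the rest of this section $\alpha$ is an action of a locally compact group $G$. For $\omega\in L(G)_*$ let $\Phi_\omega=(\omega\otimes\mathrm{id})\hat\alpha$ be the Fourier multiplier on $M=N\rtimes G$. By the slice map theorem, a von Neumann algebra $L\subset B(\mathcal H)\otimes M$ is invariant under the dual coaction exactly when $(\mathrm{id}\otimes\Phi_\omega)(L)\subset L$ for all $\omega$.

**Theorem 3.4.** *For an action $\alpha$ of a locally compact group $G$ on a von Neumann algebra $N$, the following are equivalent:*

*(i) $\alpha(N)'\cap(N\rtimes G)\subset\alpha(N)$.*

*(ii) For every Hilbert space $\mathcal H$, every von Neumann algebra $L$ with $1\otimes\alpha(N)\subset L\subset B(\mathcal H)\otimes(N\rtimes G)$ is invariant under the dual coaction.*

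*Proof.* (i) $\Rightarrow$ (ii): We may take $\omega$ positive. Put $f(g)=\omega(\lambda_g)$. Since $\Gamma$ is cocommutative, (2.3) gives $\Lambda\Phi_\omega=(f\otimes1)\Lambda$ on the elements in (2.5). By Lemma 2.3 (ii), $\Phi_\omega$ is admissible. Hence $\mathrm{id}\otimes\Phi_\omega$ preserves $\tilde L$, by Lemma 3.3 and Proposition 3.2.

For $x\in L$ it follows that
$$W_{13}^*\,(\mathrm{id}\otimes\Phi_\omega)\big(W_{13}(1\otimes x)W_{13}^*\big)\,W_{13}\in B(K)\otimes L.$$
This operator is given by the bounded strongly continuous function
$$F(g)=(1\otimes u_g^*)\,(\mathrm{id}\otimes\Phi_\omega)\big((1\otimes u_g)x(1\otimes u_g^*)\big)\,(1\otimes u_g).$$
Slicing the first leg, we get $\int h(g)F(g)\,dg\in L$ for $h\in L^1(G)$. Letting $h$ run through an approximate identity gives $(\mathrm{id}\otimes\Phi_\omega)(x)=F(e)\in L$.

(ii) $\Rightarrow$ (i): Let $w\in\alpha(N)'\cap M$ be unitary and $\mathcal H=\mathbf C^4$. The self-adjoint unitary
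$$s=e_{12}\otimes w+e_{21}\otimes w^*+(e_{34}+e_{43})\otimes1$$
commutes with $1\otimes\alpha(N)$. So $L=(1\otimes\alpha(N))+(1\otimes\alpha(N))s$ is a von Neumann algebra. By (ii),
$$(\mathrm{id}\otimes\Phi_\omega)(s)=1\otimes n_0+(1\otimes n_1)s$$
for some $n_0,n_1\in\alpha(N)$. The $(3,4)$ entry gives $n_1=\omega(1)$, and then the $(1,2)$ entry gives $\Phi_\omega(w)=\omega(1)w$. Thus $w$ is fixed by $\hat\alpha$, and $w\in\alpha(N)$. Q.E.D.

**Theorem 3.5.** *Let $\alpha$ be a strictly outer action of a locally compact group $G$ on a factor $N$. Then $H\mapsto N\rtimes H$ is a lattice isomorphism from the closed subgroups of $G$ onto the intermediate subfactors of $N\subset N\rtimes G$.*

*Proof.* For a factor $N$, the intermediate algebras invariant under the dual coaction are the algebras $N\rtimes H$ [NTs, Chapter VII.2]. This reduction is pointed out in the introduction of [BB]. So surjectivity follows from Theorem 3.4 with $\mathcal H=\mathbf C$.

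If $u_g\in N\rtimes H$, then $\lambda_g$ commutes with $L^\infty(H\backslash G)$, so $g\in H$. Hence the map is an order embedding. Q.E.D.

**Theorem 3.6.** *Let $\alpha$ be as in Theorem 3.5, and let $\beta$ be any action of $G$ on a von Neumann algebra $D$. The von Neumann algebras between $N\rtimes G$ and $(D\otimes N)\rtimes_{\beta\otimes\alpha}G$ are exactly the algebras $(E\otimes N)\rtimes G$, where $E\subset D$ is a $\beta$-invariant von Neumann subalgebra.*

*Proof.* Let $D\subset B(\mathcal H)$, with $\beta$ implemented by a unitary representation $v$. Conjugate by the function $g\mapsto v_g$, viewed in $B(\mathcal H)\otimes L^\infty(G)$. This identifies $(D\otimes N)\rtimes G$ with the subalgebra of $B(\mathcal H)\otimes M$ generated by $D\otimes\alpha(N)$ and the $v_g\otimes u_g$, and it respects the dual coactions.

By Theorem 3.4 an intermediate algebra $L$ is invariant. It contains the $v_g\otimes u_g$, so by (c) it is generated by them and $L\cap(D\otimes\alpha(N))$. The latter algebra is $E\otimes\alpha(N)$ for some $E$, by [GK]. It is normalized by the $v_g\otimes u_g$, so $E$ is $\beta$-invariant. Q.E.D.

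**Theorem 3.7.** *Let $\alpha$ be a minimal integrable action of a locally compact group $G$ on a factor $N$. Then $H\mapsto N^H$ is a lattice anti-isomorphism from the closed subgroups of $G$ onto the intermediate subfactors of $N^G\subset N$.*

*Proof.* The map $L\mapsto J_\varphi L'J_\varphi$ is an order reversing bijection from the intermediate algebras of $N\subset J_\varphi(N^G)'J_\varphi$ onto those of $N^G\subset N$. By (d) and Theorem 3.5, the former are the algebras $N\vee\{v_h;h\in H\}''$, where $v$ is the canonical implementation of $\alpha$. Since $v_h$ commutes with $J_\varphi$, the image of this algebra is $N\cap\{v_h;h\in H\}'=N^H$. Q.E.D.

*Remark 3.8.* Integrability is automatic for compact groups, but it cannot be omitted in general. Restrict a minimal action of $\mathbf T$ to a dense copy of $\mathbf Z$. The restriction is minimal, and every nontrivial subgroup of $\mathbf Z$ has fixed point algebra $N^{\mathbf T}$. So the intermediate subfactor $N^{\{\pm1\}}$ is missed.

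## 4. Quantum group case.

In this section $\alpha$ is a strictly outer action of a locally compact quantum group $(A,\Delta)$ on a factor $N$. Thus $\mathcal Q=A\otimes B(H_\varphi)$. Intermediate algebras need no longer be invariant under the dual action. In place of Fourier multipliers we use maps into $\hat A$, which play the role of the slice maps in [GK].

**Definition 4.1.** Let $\gamma:D\to D\otimes\hat A$ be a right action of $(\hat A,\Gamma)$ on a von Neumann algebra $D$, i.e. a normal unital embedding with $(\gamma\otimes\mathrm{id})\gamma=(\mathrm{id}\otimes\Gamma)\gamma$. A von Neumann subalgebra $E\subset D$ is *invariant* if $\gamma(E)\subset E\otimes\hat A$. Its *braided tensor product* with $N$ (cf. [DK]) is
$$E\boxtimes N=(\gamma(E)\otimes1)\vee(1\otimes\alpha(N))\subset D\otimes M.$$
The invariant subalgebras for the action of a quantum group on itself by comultiplication are its *right coideals*.

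Call $\zeta\in H$ *bounded* if $S_\zeta\Lambda_\varphi(n)=\alpha(n)\zeta$, $n\in\mathfrak n_\varphi$, defines a bounded operator $H_\varphi\to H$. The bounded vectors form a dense subspace, as they include $U(\xi\otimes J_\varphi\Lambda_\varphi(a))$ for $\xi\in K$ and $a\in\mathfrak n_\varphi$. For $\zeta$ bounded and $m\in\mathfrak n_\varphi$, define normal completely positive maps on $M$ by
$$F_\zeta(z)=(\mathrm{id}\otimes\omega_\zeta)\hat\alpha(z)\in\hat A,\qquad\Psi_{\zeta,m}(z)=\alpha(m)^*(F_\zeta(z)\otimes1)\alpha(m)\in M.$$

**Lemma 4.2.** *The maps $\Psi_{\zeta,m}$ are admissible, and their operators $X_{\zeta,m}$ generate $\mathcal Q$ as a $\sigma$-weakly closed two-sided ideal.*

*Proof.* Define a bounded operator $Z_\zeta:K\otimes H_\varphi\to K$ by
$$\langle Z_\zeta v,\xi'\rangle=\langle W_{12}(1\otimes S_\zeta)v,\xi'\otimes\zeta\rangle .$$
Since $W\in A\otimes\hat A$, we have $Z_\zeta(a'\otimes1)=a'Z_\zeta$ for $a'\in A'$.

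Let $z=(b\otimes1)\alpha(n)$ be as in (2.5). Then $F_\zeta(z)=(\mathrm{id}\otimes\omega)\Gamma(b)$, where $\omega(c)=\langle(c\otimes1)\alpha(n)\zeta,\zeta\rangle$. So (2.3) gives $\hat\Lambda(F_\zeta(z))=Z_\zeta\Lambda(z)$. Consequently $\Lambda(\Psi_{\zeta,m}(z))=X_{\zeta,m}\Lambda(z)$, where
$$X_{\zeta,m}v=\alpha(m)^*\big(Z_\zeta v\otimes\Lambda_\varphi(m)\big).$$
This operator commutes with $A'\otimes1$, so it belongs to $\mathcal Q$. Hence $\Psi_{\zeta,m}$ is admissible.

If the ideal were proper, there would be a nonzero central projection $p\in A$ with $X_{\zeta,m}(p\otimes1)=0$ for all $\zeta,m$. Polarization in $m$ gives
$$\alpha(m')^*\big(Z_\zeta(p\otimes1)v\otimes\Lambda_\varphi(m)\big)=0,\qquad m,m'\in\mathfrak n_\varphi,$$
so $Z_\zeta(p\otimes1)=0$. This means that $(\mathrm{id}\otimes\omega_{\alpha(n)\zeta,\zeta})(W_{12})\,p=0$ for $n\in\mathfrak n_\varphi$. Letting $n\to1$ and polarizing in $\zeta$, we obtain $W(p\otimes1)=0$, which is impossible. Q.E.D.

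For a von Neumann algebra $\mathcal L$ with $1\otimes\alpha(N)\subset\mathcal L\subset B(\mathcal K)\otimes M$, we set
$$\mathcal L_0=\{b\in B(\mathcal K)\otimes\hat A;\ b\otimes1\in\mathcal L\},$$
$$\mathcal L^c=(B(\mathcal K)\otimes M)\cap\big(\mathcal L\vee(1\otimes J\alpha(N)J)\big).$$

**Lemma 4.3.** *If $\mathcal L$ is $\psi$-semifinite, then $(\mathrm{id}\otimes\hat\alpha)(\mathcal L)\subset\mathcal L_0\otimes B(H)$ and $\mathcal L^c=\mathcal L$.*

*Proof.* By Proposition 3.2 and Lemma 4.2, $\mathrm{id}\otimes\Psi_{\zeta,m}$ preserves $\mathcal L$. Letting $m\to1$ strongly\* along a bounded net, we get $(\mathrm{id}\otimes F_\zeta)(\mathcal L)\subset\mathcal L_0$. The functionals $\omega_\zeta$ span a dense subspace of $B(H)_*$, so the first assertion follows.

By (a), $\hat\alpha$ extends to the normal homomorphism $\pi(z)=\tilde W_{12}(1\otimes z)\tilde W_{12}^*$ on $B(H)$. For $y\in J\alpha(N)J=1\otimes N'$ we have $\pi(y)=1\otimes y$. Hence $\mathrm{id}\otimes\pi$ maps $\mathcal L\vee(1\otimes J\alpha(N)J)$ into $\mathcal L_0\otimes B(H)$. Therefore $(\mathrm{id}\otimes F_\zeta)(\mathcal L^c)\subset\mathcal L_0$, and
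$$(\mathrm{id}\otimes\Psi_{\zeta,m})(\mathcal L^c)\subset\mathcal L.\tag{4.1}$$

To obtain an ample space we now let $\mathcal L$ vary. Keep $\mathcal K$ and $\mathcal K_0$ fixed, and let $\mathcal C$ be the set of all $\psi$-semifinite algebras containing $1\otimes\alpha(N)$. Put
$$\mathcal S=\{\Phi\text{ admissible};\ (\mathrm{id}\otimes\Phi)(\mathcal L^c)\subset\mathcal L\text{ for every }\mathcal L\in\mathcal C\}.$$

The unitary $1\otimes\nabla^{it}$ normalizes $B(\mathcal K)\otimes M$, $\mathfrak n$, $1\otimes\alpha(N)$ and $1\otimes J\alpha(N)J$. So $\mathrm{id}\otimes\sigma_t$ permutes $\mathcal C$ and commutes with $\mathcal L\mapsto\mathcal L^c$. It follows that $\sigma_t\mathcal S\sigma_{-t}=\mathcal S$.

Both $\mathcal L$ and $\mathcal L^c$ contain $1\otimes\alpha(N)$. So the linear space $\mathcal S$ is stable under composition with elementary maps on either side. Thus the $\sigma$-weak closure of $\{X_\Phi;\Phi\in\mathcal S\}$ is a two-sided ideal of $\mathcal Q$. By (4.1) and Lemma 4.2 it is all of $\mathcal Q$.

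Hence $\mathcal S$ is ample. Proposition 3.2, applied to $\mathcal L\subset\mathcal L^c$ and the admissible map $\mathrm{id}_M$, gives $\mathcal L^c\subset\mathcal L$. Q.E.D.

**Proposition 4.4.** *Let $L$ be any von Neumann algebra with $1\otimes\alpha(N)\subset L\subset B(\mathcal H)\otimes M$. Then the following hold:*

*(i) $L^c=L$.*

*(ii) $(\mathrm{id}\otimes\hat\alpha)(L)\subset L_0\otimes B(H)$. In particular $(\mathrm{id}\otimes\Gamma)(L_0)\subset L_0\otimes\hat A$.*

*(iii) $L=(L_0\otimes1)\vee(1\otimes\alpha(N))$.*

*Proof.* By Lemma 3.3, Lemma 4.3 applies to $\tilde L$.

(i): The unitary $W_{13}$ belongs to $B(\mathcal K)\otimes M$, so it commutes with $1\otimes J\alpha(N)J$. Hence $\tilde L^c=W_{13}(B(K)\otimes L^c)W_{13}^*$, and (i) follows from $\tilde L^c=\tilde L$.

(ii): Since $W_{13}\in B(\mathcal K)\otimes\hat A$, we have $\tilde L_0=W_{13}(B(K)\otimes L_0)W_{13}^*$. For $x\in L$, apply $\mathrm{id}\otimes\hat\alpha$ to $W_{13}(1\otimes x)W_{13}^*\in\tilde L$. By (2.2) and Lemma 4.3,
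$$W_{13}W_{14}\big(1\otimes(\mathrm{id}\otimes\hat\alpha)(x)\big)W_{14}^*W_{13}^*\in W_{13}\big(B(K)\otimes L_0\otimes B(H)\big)W_{13}^*,$$
where $H$ now occupies legs 4 and 5. Since $W_{14}\in B(K)\otimes L_0\otimes B(H)$, both unitaries can be removed.

(iii): Let $P\subset L$ be the right-hand side, and put $C=L_0\vee(1\otimes A)\subset B(\mathcal H\otimes K)$. For $x\in L$, (2.4) and (ii) give
$$(\mathrm{id}\otimes\mathrm{id}\otimes\alpha)(x)=W_{23}^*(\mathrm{id}\otimes\hat\alpha)(x)W_{23}\in C\otimes B(H).$$
As $\mathrm{id}\otimes\mathrm{id}\otimes\alpha$ is injective, $x$ commutes with $C'\otimes1$. By Lemma 2.3 (i),
$$x\in C\otimes B(H_\varphi)=(L_0\otimes1)\vee(1\otimes\mathcal Q)=P\vee(1\otimes J\alpha(N)J).$$
Thus $x\in P^c$, and $P^c=P$ by (i) applied to $P$. Q.E.D.

**Theorem 4.5.** *Let $\alpha$ be a strictly outer action of a locally compact quantum group on a factor $N$, and $\gamma$ any right action of $(\hat A,\Gamma)$ on a von Neumann algebra $D$. Then $E\mapsto E\boxtimes N$ is a lattice isomorphism from the invariant von Neumann subalgebras of $D$ onto the von Neumann algebras between $1\otimes\alpha(N)$ and $D\boxtimes N$. Its inverse is*
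$$L\mapsto\{d\in D;\ \gamma(d)\otimes1\in L\}.$$

*Proof.* Let $D\subset B(\mathcal H)$. We first show that, for invariant $E$,
$$(E\boxtimes N)_0=\gamma(E).\tag{4.2}$$
The algebra $\gamma(E)$ is invariant for the right action $\mathrm{id}\otimes\Gamma$ on $B(\mathcal H)\otimes\hat A$. Checking on generators, we get $(\mathrm{id}\otimes\hat\alpha)(E\boxtimes N)\subset\gamma(E)\otimes M$. So $b\in(E\boxtimes N)_0$ implies $(\mathrm{id}\otimes\Gamma)(b)\in\gamma(E)\otimes\hat A$, and $b\in\gamma(E)$ by Lemma 2.4. The other inclusion is clear. Thus the second map in the statement is a left inverse of the first.

Now let $L$ be intermediate. By (4.2), $L_0\subset\gamma(D)$, so $L_0=\gamma(E)$ for a von Neumann subalgebra $E\subset D$. Proposition 4.4 (ii) gives
$$(\gamma\otimes\mathrm{id})\gamma(E)=(\mathrm{id}\otimes\Gamma)(L_0)\subset\gamma(E)\otimes\hat A,$$
so $E$ is invariant. By Proposition 4.4 (iii), $L=E\boxtimes N$. Both maps preserve inclusions. Q.E.D.

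**Corollary 4.6.** *The map $B\mapsto(B\otimes1)\vee\alpha(N)$ is a lattice isomorphism from the right coideals of $(\hat A,\Gamma)$ onto the intermediate subfactors of $\alpha(N)\subset M$.*

*Proof.* Take $(D,\gamma)=(\hat A,\Gamma)$. Then $B\boxtimes N=\hat\alpha\big((B\otimes1)\vee\alpha(N)\big)$. Q.E.D.

The coideals of $L(G)$ are the algebras $L(H)$ [TT], so this gives a second proof of Theorem 3.5. We pass to fixed point algebras by the duality of coideals of [ILP, Theorem 4.6] and [KS], including the short arguments that are needed.

**Corollary 4.7.** *Let $\alpha$ be a minimal integrable action of a locally compact quantum group $(A,\Delta)$ on a factor $N$. Then*
$$B\mapsto N(B)=\{x\in N;\ \alpha(x)\in B\otimes N\}$$
*is a lattice isomorphism from the right coideals of $(A,\Delta)$ onto the intermediate subfactors of $N^\alpha\subset N$.*

*Proof.* Let $\theta$ be as in (d), and put $\theta_0(b)=\theta(b\otimes1)$. The identities $(\hat J\otimes J_\varphi)U(\hat J\otimes J_\varphi)=U^*$ and $(\hat J\otimes J_A)W(\hat J\otimes J_A)=W^*$ give $J_\varphi\theta_0(b)J_\varphi=\theta_0(J_AbJ_A)$.

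For a right coideal $C$ of $(\hat A,\Gamma)$ put $C^\dagger=A\cap(J_ACJ_A)'$. Then
$$J_\varphi\big(N\vee\theta_0(C)\big)'J_\varphi=N\cap\theta_0(J_ACJ_A)'=N(C^\dagger).$$
By Corollary 4.6, $C\mapsto N(C^\dagger)$ is therefore an order anti-isomorphism onto the intermediate subfactors of $N^\alpha\subset N$.

Given $L=N(C^\dagger)$, let $B$ be generated by the slices $(\mathrm{id}\otimes\omega)\alpha(x)$, $x\in L$. Then $\alpha(L)\subset B\otimes N$, and the identity $(\Delta\otimes\mathrm{id})\alpha=(\mathrm{id}\otimes\alpha)\alpha$ shows that $B$ is a right coideal. Since $B\subset C^\dagger$, we have $L\subset N(B)\subset N(C^\dagger)=L$. This proves surjectivity.

Conversely, let $B$ be a right coideal of $(A,\Delta)$ and put $R=B'\cap\hat A$. For $r\in R$, the element $r\otimes1$ commutes with $\Delta(B)$. Conjugating by $W$, we see that $\Gamma(r)$ commutes with $1\otimes B$. So $\Gamma(R)\subset\hat A\otimes R$, and $C=J_ARJ_A$ is a right coideal of $(\hat A,\Gamma)$.

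If $a\in C^\dagger=A\cap(B\vee\hat A')$, then
$$\Delta(a)=W^*(1\otimes a)W\in\Delta(B)\vee(1\otimes\hat A')\subset B\otimes B(K),$$
so $a\in B$ by Lemma 2.4. Thus $B=C^\dagger$. Finally, if $B_i=C_i^\dagger$ and $N(B_1)\subset N(B_2)$, then $C_1\supset C_2$, whence $B_1\subset B_2$. Q.E.D.

*Remark 4.8.* The relative commutant of $1\otimes\alpha(N)$ in $D\otimes M$ is $D\otimes1$. By (4.2), its relative commutant in $D\boxtimes N$ is therefore $D^\gamma\otimes1$. So the inclusion in Theorem 4.5 is irreducible exactly when $\gamma$ is ergodic.

When $(A,\Delta)$ is discrete and $\gamma$ is ergodic, the theorem overlaps with the results on discrete inclusions in [To], [JP]. In general $\gamma$ need not be integrable. For instance, a strictly outer flow on $N$ and any ergodic nonsingular flow on a measure space $X$ give an irreducible inclusion $N\subset L^\infty(X)\boxtimes N$. Its intermediate subfactors correspond exactly to the quotients of the flow on $X$.
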